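\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3.5cm,bottom=3.5cm,left=3.4cm,right=3.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\title[One-dependent colorings]{One-dependent colorings of graphs: \\
A linear number of colors by splitting and rewriting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Proper coloring; Finite dependence; Rewrite rule; Splitting of
operations; Tree; Lov\'asz local lemma.}
\subjclass[2020]{60G10, 05C15, 60C05, 68Q42.}

\numberwithin{equation}{subsection}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Vca}{\mathcal{V}}
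\newcommand{\Wca}{\mathcal{W}}
\newcommand{\Rca}{\mathcal{R}}
\newcommand{\Dca}{\mathcal{D}}
\newcommand{\Tfr}{\mathfrak{t}}
\newcommand{\Wt}{\mathrm{wt}}
\newcommand{\Src}{\mathrm{src}}
\newcommand{\Tgt}{\mathrm{tgt}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\Bin}{\mathrm{bin}}

\begin{document}

\begin{abstract}
    A random coloring of a graph is $1$-dependent if its restrictions to
    two disjoint sets of vertices joined by no edge are independent.
    Holroyd and Liggett constructed a stationary $1$-dependent proper
    coloring of $\Z^d$ with $4^d$ colors, proved that more than $ed$ colors
    are needed, and asked for the minimum. We show that every graph of
    degree at most $\Delta$ has a $1$-dependent proper coloring with
    $18\Delta$ colors, whose law is invariant under all automorphisms of
    the graph. The minimum for $\Z^d$ is therefore of order $d$, and the
    lattices and the regular trees carry fully invariant $1$-dependent
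    colorings. On each vertex-transitive graph of degree $\Delta$, our
    number of colors is optimal up to a factor $18$. The method has a parallel in
    the study of dendriform operads. We split a monochromatic edge into a
    left, a right, and a middle term, prove that the resulting rewrite rule
    is confluent, and take the normal form of the uniform distribution.
    This normal form is \emph{a priori} a signed measure, and a generating
    series of trees shows that it is positive. The same result holds for
    arbitrary sparse constraints on edges.
\end{abstract}

\maketitle

\begin{footnotesize}
    \tableofcontents
\end{footnotesize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
Finite dependence is the strongest of the usual mixing conditions. A random
process indexed by the vertices of a graph is $k$-dependent if its
restrictions to two sets at distance greater than $k$ are independent. It
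is not clear at first that such a process can be both homogeneous and
subject to hard local constraints. The basic test is proper coloring. No
proper coloring of $\Z$ with finitely many colors is a finite-range,
translation-equivariant function of independent identically distributed
variables (see~\cite{HSW17}), and it was long expected that stationary
finitely dependent proper colorings do not exist. Holroyd and
Liggett~\cite{HL16} showed that they do, by constructing a $1$-dependent
$4$-coloring and a $2$-dependent $3$-coloring of $\Z$. Further colorings of
the line were found in~\cite{HL15,HHL20}.
\medskip

Much less is known on other graphs. By placing an independent copy of their
coloring on each line parallel to an axis, Holroyd and Liggett obtain a
stationary $1$-dependent coloring of $\Z^d$ with $4^d$ colors. From the work
of Shearer~\cite{She85} and of Scott and Sokal~\cite{SS05} on the Lov\'asz
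local lemma, they deduce that at least $(d + 1)^{d + 1} / d^d > ed$ colors
are necessary. The open problems of~\cite{HL16} include the following ones.
\begin{enumerate}
    \item[(A)] How many colors does a stationary $1$-dependent coloring of
    $\Z^d$ require?
    \item[(B)] Are there finitely dependent colorings of $\Z^d$ and of the
    regular trees that are invariant under all automorphisms?
    \item[(C)] Each color class of a $1$-dependent coloring is a
    $1$-dependent random independent set. On which transitive graphs does
    the existence of such a set with density $1/q$ guarantee an invariant
    $1$-dependent $q$-coloring?
\end{enumerate}
\medskip

Question~(B) was answered positively by Tim\'ar~\cite{Tim24} and by Akbari
\emph{et al.}~\cite{ACD25}, the latter in connection with the limits of
distributed quantum computing. These constructions combine colorings of
paths, and their range of dependence is greater than one. For range one,
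Liggett and Tang~\cite{LT23} studied graphs made of rays with a common
origin. To our knowledge, the gap between the linear and the exponential
bounds in~(A) has remained, and it was not known whether $\Z^2$ or the
$3$-regular tree has an automorphism-invariant $1$-dependent coloring with
any finite number of colors.
\medskip

Our goal is to close this gap up to a constant factor, on all graphs at once.
We prove that \emph{every graph of degree at most $\Delta$ has an
automorphism-invariant $1$-dependent proper $q$-coloring as soon as
$q \geq 18\Delta$}. Thus the answer to~(A) lies between $ed$ and $36d$,
Question~(B) has a positive answer with the smallest possible range, and
the implication in~(C) holds on every transitive graph once $q$ is replaced
by $18q$. We do not determine the exact minimum in~(A).
Table~\ref{tab:results} compares this result with the earlier ones.
\begin{table}[ht]
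    \centering
    \begin{tabular}{c|c|c|c|c}
        Graph & Range & Colors & Invariance & Source \\ \hline \hline
        $\Z$ & $1$ & $4$ & Automorphisms & \cite{HL16} \\ \hline
        $\Z^d$ & $1$ & $4^d$ & Translations & \cite{HL16} \\ \hline
        Unimodular transitive & $2$ & $3^{\Delta(\Delta + 1)/2}$
            & Automorphisms & \cite{Tim24} \\ \hline
        Any & $4$ & $4^{\Delta(\Delta + 1)/2}$
            & Automorphisms & \cite{Tim24} \\ \hline
        Any & Depends on $\Delta$ & $\Delta + 1$
            & Automorphisms & \cite{ACD25} \\ \hline
        Any & $1$ & $18\Delta$ & Automorphisms
            & Theorem~\ref{thm:coloring}
    \end{tabular}
    \bigskip
    \caption{Finitely dependent proper colorings of graphs of degree at
    most $\Delta$.}
    \label{tab:results}
\end{table}
\medskip

The method has a parallel in algebra. Loday~\cite{Lod01} splits an associative
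product into a left part and a right part, and Loday and Ronco~\cite{LR04}
add a middle part. In his study of polydendriform operads,
Giraudo~\cite{Gir16} handles relations of this kind by working in two bases
related by partial sums and differences. A relation with several terms in
one basis can be a monomial in the other one
(see~\cite[Sections~2.1.4 and~3.1.3]{Gir16}). He then orients relations into
convergent rewrite rules and counts labeled trees
(see~\cite[Section~4.1.1]{Gir16}). We take similar steps with probability
distributions, without using any theorem on operads. Let $\pi$ be the
uniform distribution on the colors, seen as a linear combination of them.
On a monochromatic edge we impose the splitting
\begin{equation} \label{equ:intro_splitting} \tag{$\ast$}
    c \otimes c \; \equiv \;
    c \otimes \pi \; + \; \pi \otimes c \; - \; \pi \otimes \pi.
\end{equation}
In terms of differences, this is the monomial relation
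$(c - \pi) \otimes (c - \pi) \equiv 0$. The split form removes conflicts.
The monomial form shows that neither end of the edge, observed without the
other one, is affected by the removal.
\medskip

Several of our tools have the following origins. Confluence is proved by the
argument of the diamond lemma~\cite{New42,Ber78}. Without its last term,
\eqref{equ:intro_splitting} resembles a step of a resampling algorithm, and
we bound rewritings by reading them backwards, as in the work of
Moser~\cite{Mos09}, Moser and Tardos~\cite{MT10}, and Achlioptas and
Iliopoulos~\cite{AI16}. Positivity is obtained by an induction on ratios, in
the manner of Shearer~\cite{She85} and Dobrushin~\cite{Dob96}. A different
link between quadratic algebras and $1$-dependent processes on $\Z$ is
described in~\cite[Chapter~6]{PP05}.
\medskip

The paper has four sections. Section~\ref{sec:preliminaries} introduces
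conflict systems, a setting that contains proper colorings and needs no
additional argument.
\medskip

In Section~\ref{sec:relations}, we define the space of relations of a
conflict system and give its two presentations. The associated rewrite rule
does not terminate. We show that it is confluent over formal power series
(Proposition~\ref{prop:confluence}), and we encode its rewritings by trees
whose generating series converges (Lemmas~\ref{lem:backwards}
and~\ref{lem:series}). It follows that every signed measure has a unique
normal form (Theorem~\ref{thm:normal_forms}).
\medskip

Section~\ref{sec:process} studies the normal forms of the product
distributions. They satisfy all the identities required of the marginals of
a $1$-dependent process, as well as an insertion formula at each vertex
(Proposition~\ref{prop:identities}). This formula gives their positivity
(Proposition~\ref{prop:positivity}) and leads to our main result
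(Theorem~\ref{thm:process}).
\medskip

Finally, Section~\ref{sec:consequences} returns to colorings
(Theorem~\ref{thm:coloring}). We prove a lower bound on all regular graphs
(Proposition~\ref{prop:lower_bound}), draw the consequences for
Questions~(A), (B), and~(C) (Theorem~\ref{thm:transitive}), and treat list
colorings, edge colorings, and homomorphisms
(Proposition~\ref{prop:variants}).
\bigskip

{\it Notations and general conventions.}
All vector spaces are real, and $[n]$ is the set $\{1, \dots, n\}$. Graphs
are simple, finite or infinite, and have degree at most $\Delta$, where
$\Delta \geq 1$ is an integer. We see an edge $uw$ as the set $\{u, w\}$, and
we write $S - v$ for $S \setminus \{v\}$. Throughout,
\begin{equation*}
    \beta := \frac{1}{18\Delta}
    \qquad \mbox{and} \qquad
    \kappa := \frac{5}{3}.
\end{equation*}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
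\section{Preliminaries: finite dependence and conflict systems}
\label{sec:preliminaries}
We first express $1$-dependence by identities between finite tensors. We
then describe the constraints to be satisfied.

\subsection{One-dependent processes} \label{subsec:processes}
Let $G$ be a graph, and let $A_v$ be a nonempty finite set of
\emph{letters} for each vertex $v$. For a finite set $S$ of vertices, a
\emph{configuration} on $S$ is an element $x$ of
$A_S := \prod_{v \in S} A_v$. Its restriction to $S' \subseteq S$ is
$x|_{S'}$, and $x^{u \leftarrow a}$ is obtained from $x$ by putting the
letter $a$ at $u$.
\medskip

We denote by $\Vca_S$ the vector space with basis $A_S$, and by $\nu(x)$ the
coefficient of $x$ in $\nu \in \Vca_S$. The elements of $\Vca_S$ are thus
the signed measures on $A_S$. We have $\Vca_\emptyset = \R$, and we identify
$\Vca_{S_1 \sqcup S_2}$ with $\Vca_{S_1} \otimes \Vca_{S_2}$. For $v \in S$,
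the linear map
\begin{equation}
    M_v : \Vca_S \to \Vca_{S - v}, \qquad M_v x := x|_{S - v},
\end{equation}
sends a measure to its marginal on $S - v$.
\medskip

Two sets of vertices are \emph{separated} if they are disjoint and no edge
joins them. A process $(X_v)$, with $X_v \in A_v$, is \emph{$1$-dependent} if
its restrictions to any two separated sets are independent. It is enough to
check this for finite sets. By the Kolmogorov extension theorem, a family of
elements $P_S \in \Vca_S$, indexed by the finite sets of vertices, is
therefore the family of marginals of a $1$-dependent process if and only if
all $P_S$ have nonnegative coefficients and
\begin{subequations}
\begin{equation} \label{equ:marginal}
    P_\emptyset = 1, \qquad M_v P_S = P_{S - v}, \qquad v \in S,
\end{equation}
\begin{equation} \label{equ:product}
    P_{S_1 \sqcup S_2} = P_{S_1} \otimes P_{S_2},
    \qquad S_1 \mbox{ and } S_2 \mbox{ separated}.
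\end{equation}
\end{subequations}

\subsection{Conflict systems}
A \emph{conflict system} on $G$ consists of the sets $A_v$, of a probability
distribution $\pi_v$ on each $A_v$ giving positive mass to every letter, and
of a set $F_{uw} \subseteq A_u \times A_w$ of \emph{forbidden pairs} for each
ordered pair $(u, w)$ of adjacent vertices. We require that
$(a, b) \in F_{uw}$ if and only if $(b, a) \in F_{wu}$. The system is
\emph{sparse} if, for all adjacent vertices $u$ and $w$,
\begin{equation} \label{equ:sparse}
    \sum_{a \,:\, (a, b) \in F_{uw}} \pi_u(a) \; \leq \; \beta,
    \qquad b \in A_w.
\end{equation}
\medskip

A configuration $x \in A_S$ \emph{violates} the edge $uw$ if $u, w \in S$ and
$(x_u, x_w) \in F_{uw}$. It is \emph{admissible} if it violates no edge. We
denote by $\Wca_S$ the subspace of $\Vca_S$ spanned by the admissible
configurations, and we set $\pi_S := \bigotimes_{v \in S} \pi_v \in \Vca_S$.
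\medskip

For instance, in the \emph{$q$-coloring system} all $A_v$ are equal to $[q]$,
all $\pi_v$ are uniform, and the forbidden pairs are the pairs $(c, c)$. Its
admissible configurations are the proper colorings, and it is sparse as soon
as $q \geq 18\Delta$.
\medskip

For $u \in S$, let $E_u : \Vca_S \to \Vca_S$ be the linear map that redraws
the letter at $u$, that is,
\begin{equation}
    E_u x := \sum_{a \in A_u} \pi_u(a) \, x^{u \leftarrow a}
    = \pi_u \otimes x|_{S - u}.
\end{equation}
The maps $E_u$, $u \in S$, commute with each other.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Splitting of conflicts} \label{sec:relations}
In this section, we fix a conflict system and a finite set $S$ of vertices.
We construct a subspace $\Rca_S$ of $\Vca_S$ and show that, when the system
is sparse, it is a complement of $\Wca_S$.

\subsection{Construction and properties}

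\subsubsection{Definition and presentation}
For a forbidden pair $(a, b) \in F_{uw}$, define three elements of
$\Vca_{\{u\}} \otimes \Vca_{\{w\}}$ by
\begin{equation}
    a \prec b := a \otimes \pi_w, \qquad
    a \succ b := \pi_u \otimes b, \qquad
    a \wedge b := - \pi_u \otimes \pi_w.
\end{equation}
We want to identify $a \otimes b$ with the sum of these three parts. The
\emph{space of relations} $\Rca_S$ is accordingly the subspace of $\Vca_S$
spanned by the elements
\begin{equation} \label{equ:relation}
    x - \left(E_w x + E_u x - E_u E_w x\right),
    \qquad x \in A_S \mbox{ violating } uw.
\end{equation}

\subsubsection{Alternative presentation}
For $a \in A_v$, set $\bar a := a - \pi_v \in \Vca_{\{v\}}$. The
element~\eqref{equ:relation} is $(1 - E_u)(1 - E_w) x$. Hence $\Rca_S$ is
also spanned by the monomials
\begin{equation} \label{equ:monomial}
    \bar a \otimes \bar b \otimes y,
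    \qquad uw \subseteq S \mbox{ an edge}, \enspace (a, b) \in F_{uw},
    \enspace y \in A_{S \setminus uw}.
\end{equation}
This second presentation shows how $\Rca_S$ varies with $S$.

\begin{Lemma} \label{lem:stability}
    For any $v \in S$,
    \begin{equation} \label{equ:stability_marginal}
        M_v \Rca_S \subseteq \Rca_{S - v}
        \qquad \mbox{and} \qquad
        M_v \Wca_S \subseteq \Wca_{S - v}.
    \end{equation}
    For any decomposition $S = S_1 \sqcup S_2$, we have
    $\Rca_{S_1} \otimes \Vca_{S_2} \subseteq \Rca_S$. If moreover $S_1$ and
    $S_2$ are separated, then
    $\Wca_{S_1} \otimes \Wca_{S_2} \subseteq \Wca_S$.
\end{Lemma}
\begin{proof}
    The coefficients of $\bar a$ sum to zero, and so do those of $\bar b$.
    Thus $M_v$ sends~\eqref{equ:monomial} to zero when $v \in uw$, and to
    $\bar a \otimes \bar b \otimes M_v y$ otherwise. A restriction of an
    admissible configuration is admissible. This
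    proves~\eqref{equ:stability_marginal}. The tensor product of a
    monomial~\eqref{equ:monomial} on $S_1$ with a configuration on $S_2$ is
    such a monomial on $S$. Finally, if $S_1$ and $S_2$ are separated, each
    edge contained in $S$ is contained in one of them.
\end{proof}

\subsubsection{Confluence}
A redrawn letter can create a new conflict, so the rule obtained by
orienting~\eqref{equ:relation} does not terminate. We therefore count the
redrawn letters with a formal variable $t$, and consider the rewrite rule
\begin{equation} \label{equ:rule}
    x \enspace \to \enspace t E_w x + t E_u x - t^2 E_u E_w x,
    \qquad x \in A_S \mbox{ violating } uw,
\end{equation}
on $\Vca_S[[t]]$. For $B \subseteq S$, set
$D_B := \prod_{u \in B} (1 - t E_u)$. The difference of the two sides
of~\eqref{equ:rule} is $D_{uw} x$. We call the elements $D_e x$, where $x$
violates the edge $e$, the \emph{graded relations}. At $t = 1$ they become
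the elements~\eqref{equ:relation}.

\begin{Proposition} \label{prop:confluence}
    There is an $\R[[t]]$-linear map
    $\rho_t : \Vca_S[[t]] \to \Wca_S[[t]]$ that fixes every admissible
    configuration and sends every graded relation to zero.
\end{Proposition}
\begin{proof}
    For each nonadmissible $x$, choose an edge $e(x)$ violated by $x$. Define
    an $\R[[t]]$-linear endomorphism $K$ of $\Vca_S[[t]]$ by $Kx := 0$ if $x$
    is admissible and $Kx := x - D_{e(x)} x$ otherwise. Since $K$ is
    divisible by $t$, the map $1 - K$ is invertible. Let $\Pi$ be the
    projection that fixes the admissible configurations and kills the other
    ones, and set
    \begin{equation}
        \rho_t := \Pi \, (1 - K)^{-1}.
    \end{equation}
    If $x$ is admissible, then $\rho_t(x) = x$. If it is not, then
    $\rho_t(D_{e(x)} x) = \Pi x = 0$.
    \smallskip

    Let $\Dca$ be the $\R[[t]]$-module generated by the images under
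    $\rho_t$ of all graded relations. Consider a configuration $x$ violating
    an edge $e$, and set $e' := e(x)$. As the maps $E_u$ commute,
    \begin{equation} \label{equ:critical}
        D_e \, D_{e' \setminus e} \, x
        = D_{e \cup e'} \, x
        = D_{e'} \, D_{e \setminus e'} \, x.
    \end{equation}
    The element $D_{e' \setminus e} \, x - x$ is $t$ times an
    $\R[t]$-linear combination of configurations that agree with $x$ on $e$.
    All of them violate $e$. Hence the image under $\rho_t$ of the left-hand
    side of~\eqref{equ:critical} belongs to $\rho_t(D_e x) + t\Dca$. In the
    same way, the image of the right-hand side belongs to
    $\rho_t(D_{e'} x) + t\Dca$, which is $t\Dca$. Therefore
    $\rho_t(D_e x) \in t\Dca$.
    \smallskip

    We have shown that $\Dca \subseteq t\Dca$. The elements of $\Dca$ are
    then divisible by all powers of $t$, so that $\Dca = 0$.
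\end{proof}

\subsection{Runs, trees, and normal forms}
From now on, the conflict system is sparse. In order to set $t = 1$ in
Proposition~\ref{prop:confluence}, we compute $\rho_t$ with a strategy that is
easy to record.

\subsubsection{Runs}
Number the neighbors of each vertex by distinct elements of $[\Delta]$. A
\emph{state} is a pair $(z, L)$, where $z \in A_S$ and $L$ is a word on $S$
such that each edge violated by $z$ has an end occurring in $L$. A vertex may
occur several times in $L$. When $L$ is empty, $z$ is admissible.
\medskip

Let $(z, L)$ be a state with $L = L'u$. If $z$ violates no edge at $u$, there
is one \emph{step} from this state. It has label $\bullet$ and weight $1$,
and leads to $(z, L')$. Otherwise, let $w$ be the neighbor of $u$ with the
least number $i$ such that $z$ violates $uw$. The steps from $(z, L)$ are
then the following ones, where $a \in A_u$ and $b \in A_w$.
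\begin{equation} \label{equ:steps}
    \begin{array}{c|c|c}
        \mbox{Label} & \mbox{New state} & \mbox{Weight} \\ \hline
        \succ_i & \left(z^{u \leftarrow a}, L\right) & t \, \pi_u(a) \\
        \prec_i & \left(z^{w \leftarrow b}, Lw\right) & t \, \pi_w(b) \\
        \wedge_i & \left(z^{u \leftarrow a, \, w \leftarrow b}, Lw\right)
            & -t^2 \, \pi_u(a) \, \pi_w(b)
    \end{array}
\end{equation}
We call these steps \emph{rewritings}. Each redrawn vertex occurs in the new
word, so every step does lead to a state.
\medskip

A \emph{run} $r$ is a finite sequence of consecutive steps. It is
\emph{complete} if its last word is empty. Its first and last configurations
are $\Src(r)$ and $\Tgt(r)$. Its \emph{weight} $\Wt_t(r)$ is the product of
the weights of its steps, and $|r| := |\Wt_1(r)|$. Its \emph{record} is the
sequence of the labels of its steps. The first word and the record determine
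all the successive words, and hence the vertices $u$ and $w$ involved in each
step.
\medskip

For example, consider the $q$-coloring system on the path with edges $uv$ and
$vw$, where $u$ and $w$ are the neighbors number $1$ and $2$ of $v$. Writing
colorings in the order $u, v, w$, the run
\begin{equation} \label{equ:example_run}
    (111, v) \xrightarrow{\prec_1} (211, vu)
    \xrightarrow{\bullet} (211, v)
    \xrightarrow{\wedge_2} (231, vw)
    \xrightarrow{\bullet} (231, v)
    \xrightarrow{\bullet} (231, \epsilon)
\end{equation}
is complete and has weight $-t^3 / q^3$.

\begin{Lemma} \label{lem:expansion}
    For any state $(z, L)$ and any $n \geq 1$, the element
    \begin{equation} \label{equ:expansion}
        z - \sum_{r \in C_n} \Wt_t(r) \, \Tgt(r)
          - \sum_{r \in U_n} \Wt_t(r) \, \Tgt(r)
    \end{equation}
    is an $\R[t]$-linear combination of graded relations. Here $C_n$ is the
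    finite set of the complete runs from $(z, L)$ with fewer than $n$
    rewritings, and $U_n$ is the finite set of the runs from $(z, L)$ whose
    last step is their $n$th rewriting.
\end{Lemma}
\begin{proof}
    From any state $(z', L')$, perform steps $\bullet$ as long as possible.
    Either we reach the empty word, or we reach a state from which the steps
    are given by~\eqref{equ:steps}. In the second case, the weighted sum of
    the new configurations is the right-hand side of~\eqref{equ:rule} for
    $z'$, and differs from $z'$ by a graded relation. Applied to $(z, L)$,
    this proves the statement for $n = 1$. Applied to the last state of each
    run of $U_n$, it gives the passage from $n$ to $n + 1$.
\end{proof}

The next lemma is the only place where~\eqref{equ:sparse} is used.

\begin{Lemma} \label{lem:backwards}
    Let $L$ be a word on $S$, let $\omega$ be a sequence of labels of which
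    $n$ are different from $\bullet$, and let $x \in A_S$. Then
    \begin{equation} \label{equ:backwards}
        \sum_r \pi_S(\Src(r)) \, |r| \; \leq \; \beta^n \, \pi_S(x),
    \end{equation}
    where $r$ ranges over the runs with first word $L$, record $\omega$, and
    last configuration $x$.
\end{Lemma}
\begin{proof}
    We use induction on the length of $\omega$. The statement is clear for
    the empty sequence, and a final label $\bullet$ changes neither the
    configuration nor the weight. Assume that the last step is a rewriting.
    Its vertices $u$ and $w$ are determined by $L$ and $\omega$. Group the
    runs according to the configuration $y$ preceding this step. By induction,
    the left-hand side of~\eqref{equ:backwards} is at most
    $\beta^{n - 1} \sum_y \pi_S(y) \, p(y)$, where $p(y)$ is the absolute
    value at $t = 1$ of the weight of the step from $y$ to $x$.
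    \smallskip

    If the last label is $\succ_i$, then $y = x^{u \leftarrow a}$ with
    $(a, x_w) \in F_{uw}$, and
    \begin{equation}
        \pi_S(y) \, p(y) = \pi_S(y) \, \pi_u(x_u) = \pi_S(x) \, \pi_u(a).
    \end{equation}
    By~\eqref{equ:sparse}, the sum over $a$ is at most $\beta \, \pi_S(x)$.
    The case of $\prec_i$ is the same, with $u$ and $w$ exchanged. If the last
    label is $\wedge_i$, then $y = x^{u \leftarrow a, \, w \leftarrow b}$
    with $(a, b) \in F_{uw}$, and
    $\pi_S(y) \, p(y) = \pi_S(x) \, \pi_u(a) \, \pi_w(b)$. Summing first
    over $a$ and then over $b$ gives again at most $\beta \, \pi_S(x)$.
\end{proof}

\subsubsection{Record trees}
A \emph{record tree} is a planar rooted tree whose leaves are labeled by
$\bullet$ and whose internal nodes are either unary and labeled by some
$\succ_i$, or binary and labeled by some $\prec_i$ or $\wedge_i$, with
$i \in [\Delta]$. We denote by $\Int(\Tfr)$ the number of internal nodes of
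$\Tfr$ and by $\Bin(\Tfr)$ the number of its binary nodes. The tree is
\emph{even} or \emph{odd} according to the parity of the number of its nodes
with a label $\wedge_i$.
\medskip

A step whose label has arity $k$ changes the length of the word by $k - 1$.
Consequently, the record of a complete run whose first word has length $\ell$
is the prefix reading of a unique sequence of $\ell$ record trees. For
instance, the record of~\eqref{equ:example_run} is the prefix reading of the
odd tree ${\prec_1}(\bullet, {\wedge_2}(\bullet, \bullet))$.

\begin{Lemma} \label{lem:series}
    Let $g_+$ (resp. $g_-$) be the sum of
    $\beta^{\Int(\Tfr)} \kappa^{\Bin(\Tfr)}$ over all even (resp. odd)
    record trees $\Tfr$. Then
    \begin{equation} \label{equ:series_bounds}
        g_+ \leq \frac{87}{68}, \qquad
        g_- \leq \frac{15}{68}, \qquad
        g_+ + g_- \leq \frac{3}{2}.
    \end{equation}
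\end{Lemma}
\begin{proof}
    Let $g_\pm^{(h)}$ be the same sums restricted to trees of height at most
    $h$, so that $g_+^{(0)} = 1$ and $g_-^{(0)} = 0$. Given two subtrees and
    $i \in [\Delta]$, one of the root labels $\prec_i$ and $\wedge_i$ produces
    an even tree and the other one an odd tree. Since $\beta\Delta = 1/18$,
    \begin{equation} \label{equ:series_recurrence}
        \begin{split}
        g_+^{(h + 1)} & = 1 + \frac{1}{18} \, g_+^{(h)}
            + \frac{5}{54} \left(g_+^{(h)} + g_-^{(h)}\right)^2, \\
        g_-^{(h + 1)} & = \frac{1}{18} \, g_-^{(h)}
            + \frac{5}{54} \left(g_+^{(h)} + g_-^{(h)}\right)^2.
        \end{split}
    \end{equation}
    The pair $(87/68, 15/68)$ is a fixed point of this recurrence. Indeed,
    its sum is $3/2$, we have
    $\frac{5}{54} \cdot \frac{9}{4} = \frac{5}{24}$, and
    \begin{equation}
        \frac{17}{18} \cdot \frac{87}{68} = 1 + \frac{5}{24},
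        \qquad
        \frac{17}{18} \cdot \frac{15}{68} = \frac{5}{24}.
    \end{equation}
    The right-hand sides of~\eqref{equ:series_recurrence} are nondecreasing
    in their nonnegative arguments. Hence the bounds hold for all $h$ by
    induction, and they pass to the limit.
\end{proof}

\subsubsection{Normal forms}

\begin{Theorem} \label{thm:normal_forms}
    For any sparse conflict system and any finite set $S$ of vertices,
    \begin{equation} \label{equ:direct_sum}
        \Vca_S = \Wca_S \oplus \Rca_S.
    \end{equation}
    Moreover, the projection $\rho$ onto $\Wca_S$ along $\Rca_S$ satisfies,
    for any state $(z, L)$,
    \begin{equation} \label{equ:run_formula}
        \rho(z) = \sum_r \Wt_1(r) \, \Tgt(r),
    \end{equation}
    where $r$ ranges over the complete runs from $(z, L)$. This sum converges
    absolutely.
\end{Theorem}
\begin{proof}
    Fix a state $(z, L)$ and let $\ell$ be the length of $L$. Let $s_n$ be
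    the number of sequences of $\ell$ record trees having $n$ internal nodes
    in total. By Lemma~\ref{lem:series} and since $\kappa \geq 1$, we have
    $\sum_n s_n \beta^n \leq (3/2)^\ell$.
    \smallskip

    Summing~\eqref{equ:backwards} over $x$ shows that the runs from $(z, L)$
    with a given record containing $n$ rewritings satisfy
    $\sum_r |r| \leq \beta^n / \pi_S(z)$. Complete runs with $n$ rewritings
    have at most $s_n$ different records. The same holds for the runs of
    $U_n$. Indeed, appending to the record of such a run as many labels
    $\bullet$ as there are letters in its last word gives the prefix reading
    of $\ell$ record trees, and the record is recovered by deleting the final
    labels $\bullet$. Therefore,
    \begin{equation} \label{equ:convergence}
        \sum_{r \text{ complete}} |r| \leq \frac{(3/2)^\ell}{\pi_S(z)}
        \qquad \mbox{and} \qquad
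        \sum_{r \in U_n} |r| \leq \frac{s_n \beta^n}{\pi_S(z)}
        \xrightarrow[n \to \infty]{} 0.
    \end{equation}
    \smallskip

    Apply now the map $\rho_t$ of Proposition~\ref{prop:confluence}
    to~\eqref{equ:expansion}. Complete runs end at admissible configurations,
    and the weights of the runs of $U_n$ are divisible by $t^n$. As $n$ is
    arbitrary, we obtain the equality of formal power series
    \begin{equation}
        \rho_t(z) = \sum_{r \text{ complete}} \Wt_t(r) \, \Tgt(r).
    \end{equation}
    By~\eqref{equ:convergence}, this series converges absolutely at $t = 1$.
    Every configuration $z$ belongs to a state, since $L$ can list all of
    $S$. We thus define a linear map $\rho : \Vca_S \to \Wca_S$ by evaluating
    $\rho_t(z)$ at $t = 1$, and~\eqref{equ:run_formula} holds for every
    state.
    \smallskip

    The map $\rho$ fixes $\Wca_S$. Each identity $\rho_t(D_e x) = 0$ is a
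    linear relation with polynomial coefficients between finitely many of the
    series $\rho_t(z)$, so it can be evaluated at $t = 1$. Hence $\rho$
    vanishes on $\Rca_S$, and $\Wca_S \cap \Rca_S = 0$. Finally, at $t = 1$
    the element~\eqref{equ:expansion} belongs to $\Rca_S$, and
    by~\eqref{equ:convergence} it tends to $z - \rho(z)$. Since $\Rca_S$ is a
    subspace of a finite-dimensional space, it is closed, and
    $z - \rho(z) \in \Rca_S$. This proves~\eqref{equ:direct_sum} and
    identifies $\rho$ with the projection.
\end{proof}

We call $\rho(\nu)$ the \emph{normal form} of $\nu \in \Vca_S$.
By~\eqref{equ:direct_sum}, it does not depend on the numbering of the
neighbors, nor on any other choice made above.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The one-dependent process} \label{sec:process}
We keep a sparse conflict system and let the finite set $S$ vary. The
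process is obtained by taking the normal forms of the product distributions.

\subsection{Construction and identities}
For any finite set $S$ of vertices, let
\begin{equation}
    P_S := \rho(\pi_S).
\end{equation}
In other words, $P_S$ is the unique element of $\Wca_S$ that is congruent to
$\pi_S$ modulo $\Rca_S$. In particular, $P_\emptyset = 1$ and
$P_{\{v\}} = \pi_v$.

\begin{Proposition} \label{prop:identities}
    The family $(P_S)$ satisfies~\eqref{equ:marginal}
    and~\eqref{equ:product}. Moreover, for any finite set $S$ and any
    $v \in S$,
    \begin{equation} \label{equ:insertion}
        P_S = \rho\left(P_{S - v} \otimes \pi_v\right).
    \end{equation}
\end{Proposition}
\begin{proof}
    We use Lemma~\ref{lem:stability} three times. First, $M_v P_S$ belongs
    to $\Wca_{S - v}$ and is congruent to $M_v \pi_S = \pi_{S - v}$ modulo
    $\Rca_{S - v}$. It is hence $P_{S - v}$.
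    \smallskip

    Second, if $S$ is the union of two separated sets $S_1$ and $S_2$, then
    $P_{S_1} \otimes P_{S_2}$ belongs to $\Wca_S$ and
    \begin{equation}
        P_{S_1} \otimes P_{S_2} - \pi_S
        = \left(P_{S_1} - \pi_{S_1}\right) \otimes P_{S_2}
        + \pi_{S_1} \otimes \left(P_{S_2} - \pi_{S_2}\right)
    \end{equation}
    belongs to $\Rca_S$. This gives~\eqref{equ:product}.
    \smallskip

    Third, $P_{S - v} \otimes \pi_v - \pi_S =
    (P_{S - v} - \pi_{S - v}) \otimes \pi_v$ belongs to $\Rca_S$, which
    gives~\eqref{equ:insertion}.
\end{proof}

For example, consider the $q$-coloring system and let $S$ be an edge. We have
\begin{equation}
    P_S = \pi_S - \frac{1}{q(q - 1)} \sum_{c \in [q]} \bar c \otimes \bar c,
\end{equation}
because the right-hand side has coefficient $0$ on each pair $(c, c)$. Its
coefficient on every other pair is $1 / (q(q - 1))$. More generally, let $S$
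induce a star with $m$ leaves. The leaves are independent and uniform by
Proposition~\ref{prop:identities}, and $P_S$ is invariant under permutations
of the colors. Thus $P_S(x) = q^{-m} / (q - j)$ for any proper coloring $x$
using $j$ different colors on the leaves.

\subsection{Positivity}
It remains to show that the coefficients of $P_S$ are nonnegative. The point
of confluence is that~\eqref{equ:insertion} holds for \emph{every} vertex $v$
of $S$, which lets us compare any two admissible configurations. Let us write
\begin{equation}
    f_S(x) := \frac{P_S(x)}{\pi_S(x)}, \qquad x \in A_S.
\end{equation}

\begin{Proposition} \label{prop:positivity}
    For any finite set $S$ and any admissible $x \in A_S$, we have
    $f_S(x) > 0$ and
    \begin{equation} \label{equ:ratio}
        \frac{53}{68} \; \leq \;
        \frac{f_S(x)}{f_{S - v}\left(x|_{S - v}\right)}
        \; \leq \; \frac{87}{68},
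        \qquad v \in S.
    \end{equation}
\end{Proposition}
\begin{proof}
    We proceed by induction on the cardinality of $S$, starting from
    $f_\emptyset = 1$. Let $v \in S$ and set $T := S - v$.
    \smallskip

    Let $y$ and $y'$ be admissible configurations on $T$ that agree outside
    a subset $B$ of $T$. Removing the vertices of $B$ one at a time, the
    induction hypothesis gives
    \begin{equation}
        f_T(y') \leq \left(\frac{87}{68}\right)^{|B|}
            f_{T \setminus B}\left(y|_{T \setminus B}\right)
        \qquad \mbox{and} \qquad
        f_T(y) \geq \left(\frac{53}{68}\right)^{|B|}
            f_{T \setminus B}\left(y|_{T \setminus B}\right).
    \end{equation}
    As $87/53 < 5/3 = \kappa$, we deduce that
    \begin{equation} \label{equ:comparison}
        0 < f_T(y') \leq \kappa^{|B|} f_T(y).
    \end{equation}
    \smallskip

    The coefficient of $z \in A_S$ in $P_T \otimes \pi_v$ is
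    $f_T(z|_T) \, \pi_S(z)$, and it is zero unless $z|_T$ is admissible. When
    $z|_T$ is admissible, all edges violated by $z$ contain $v$, so that
    $(z, v)$ is a state. By~\eqref{equ:insertion}
    and~\eqref{equ:run_formula},
    \begin{equation} \label{equ:sum_over_trees}
        P_S(x) = \sum_\Tfr \sigma(\Tfr),
        \qquad
        \sigma(\Tfr) :=
        \sum_r f_T\left(\Src(r)|_T\right) \pi_S(\Src(r)) \, \Wt_1(r).
    \end{equation}
    Here $\Tfr$ ranges over the record trees, and $r$ ranges over the complete
    runs with first word $v$, record $\Tfr$, and last configuration $x$, such
    that $\Src(r)|_T$ is admissible.
    \smallskip

    Set $\lambda := f_T(x|_T) \, \pi_S(x)$, which is positive. Since $x$ is
    admissible, the tree reduced to a leaf is the record of exactly one such
    run, and $\sigma(\bullet) = \lambda$. For a general tree $\Tfr$, all
    terms of $\sigma(\Tfr)$ are positive if $\Tfr$ is even and negative if
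    $\Tfr$ is odd. Along a run with record $\Tfr$, a vertex of $T$ can be
    redrawn only if it is appended to the word at some step, and there are
    exactly $\Bin(\Tfr)$ steps that append a vertex. Hence $\Src(r)|_T$ and
    $x|_T$ differ on at most $\Bin(\Tfr)$ vertices.
    By~\eqref{equ:comparison} and Lemma~\ref{lem:backwards},
    \begin{equation}
        |\sigma(\Tfr)|
        \leq \kappa^{\Bin(\Tfr)} f_T(x|_T) \sum_r \pi_S(\Src(r)) \, |r|
        \leq \beta^{\Int(\Tfr)} \kappa^{\Bin(\Tfr)} \, \lambda.
    \end{equation}
    \smallskip

    To bound~\eqref{equ:sum_over_trees} from above, we keep only the even
    trees. To bound it from below, we keep only the leaf and the odd trees.
    This gives
    \begin{equation}
        (1 - g_-) \, \lambda \; \leq \; P_S(x) \; \leq \; g_+ \, \lambda.
    \end{equation}
    Lemma~\ref{lem:series} now yields~\eqref{equ:ratio}, and in particular
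    $f_S(x) > 0$.
\end{proof}

\begin{Theorem} \label{thm:process}
    For any sparse conflict system on a graph $G$, there is a $1$-dependent
    process $X = (X_v)$ with the following properties.
    \begin{enumerate}
        \item[(i)] For each edge $uw$, almost surely
        $(X_u, X_w) \notin F_{uw}$.
        \item[(ii)] For each vertex $v$, the law of $X_v$ is $\pi_v$.
        \item[(iii)] For each finite set $S$, the law of $X|_S$ depends only
        on the conflict system induced on $S$, and it is transported by the
        isomorphisms of such systems.
        \item[(iv)] For each finite set $S$, each $v \in S$, and each
        admissible $x \in A_S$, the event $X|_S = x$ has positive probability
        and
        \begin{equation}
            \frac{53}{68} \, \pi_v(x_v) \; \leq \;
            \Prob\left(X_v = x_v \;\middle|\; X|_{S - v} = x|_{S - v}\right)
            \; \leq \; \frac{87}{68} \, \pi_v(x_v).
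        \end{equation}
    \end{enumerate}
\end{Theorem}
\begin{proof}
    The elements $P_S$ vanish on the nonadmissible configurations, and they
    are positive on the other ones by Proposition~\ref{prop:positivity}. By
    Proposition~\ref{prop:identities} and
    Section~\ref{subsec:processes}, they are the marginals of a $1$-dependent
    process. Properties~(i) and~(ii) follow from $P_S \in \Wca_S$ and
    $P_{\{v\}} = \pi_v$. Property~(iii) holds because $\Wca_S$, $\Rca_S$, and
    $\pi_S$ are defined from the induced system without any choice.
    Property~(iv) restates Proposition~\ref{prop:positivity}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Colorings and further constraints} \label{sec:consequences}
We now specialize Theorem~\ref{thm:process} and check that the order of
magnitude it provides cannot be improved.

\subsection{Proper colorings}

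\subsubsection{Existence}

\begin{Theorem} \label{thm:coloring}
    For any integers $\Delta \geq 1$ and $q \geq 18\Delta$, every graph of
    degree at most $\Delta$ has a $1$-dependent proper $q$-coloring. Its law
    is invariant under all automorphisms of the graph and under all
    permutations of the colors, and its restriction to a finite set of
    vertices depends only on the induced subgraph.
\end{Theorem}
\begin{proof}
    The $q$-coloring system is sparse because $1/q \leq \beta$. Automorphisms
    of the graph and permutations of the colors induce isomorphisms between
    its finite induced systems. We conclude by Theorem~\ref{thm:process}.
\end{proof}

\subsubsection{A lower bound}
A \emph{hard-core process} is a process with values in $\{0, 1\}$ in which
two adjacent vertices almost surely do not both have value $1$. The following
bound is of the type studied in~\cite{She85,SS05,HL16}. We include a short
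proof that applies to all regular graphs.

\begin{Proposition} \label{prop:lower_bound}
    If a $\Delta$-regular graph has a $1$-dependent hard-core process $Y$
    with $\Prob(Y_v = 1) = p$ for all vertices $v$, then
    $p \leq 1 / (\Delta + 1)$.
\end{Proposition}
\begin{proof}
    Fix $\theta \in (0, 1)$. Let $\xi_v := Y_v \eta_v$, where the $\eta_v$
    are Bernoulli variables of parameter $\theta$, independent of each other
    and of $Y$. Then $\xi$ is again a $1$-dependent hard-core process. For a
    finite set $B$, let $Z(B)$ be the probability that $\xi$ vanishes on $B$.
    It is at least $(1 - \theta)^{|B|} > 0$. We write $N[u]$ for the set made
    of $u$ and its neighbors.
    \smallskip

    Let $S$ be the ball of radius $n$ around a vertex $o$. For $u \in S$, let
    $h(u) \, Z(S)$ be the probability that $u$ is the only vertex of $S$
    where $\xi$ is $1$. Exchanging the two values of $\eta_u$ shows that
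    \begin{equation} \label{equ:h_upper}
        h(u) \leq \frac{\theta}{1 - \theta}.
    \end{equation}
    Since $\xi$ is hard-core and $1$-dependent,
    $h(u) \, Z(S) = \theta p \, Z(S \setminus N[u])$. Now $\xi$ vanishes on
    $S \setminus N[u]$ when it vanishes on $S$, and also when it has a single
    $1$ in $S$, located in $N[u]$. These events are disjoint, so that
    \begin{equation}
        h(u) \geq \theta p \Bigl(1 + \sum_{w \in N[u] \cap S} h(w)\Bigr).
    \end{equation}
    By induction on $j \leq n$, we obtain
    $h(u) \geq \theta p \, (\theta p (\Delta + 1))^j$ whenever $u$ is at
    distance at most $n - j$ from $o$. Taking $u = o$ and $j = n$, and
    comparing with~\eqref{equ:h_upper} for large $n$, gives
    $\theta p (\Delta + 1) \leq 1$. It remains to let $\theta$ tend to $1$.
\end{proof}

\subsubsection{Transitive graphs}

\begin{Theorem} \label{thm:transitive}
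    Let $G$ be a graph of degree $\Delta \geq 1$ and let $\Gamma$ be a group
    of automorphisms acting transitively on its vertices. The least number
    $q(G, \Gamma)$ of colors of a $\Gamma$-invariant $1$-dependent proper
    coloring of $G$ satisfies
    \begin{equation}
        \Delta + 1 \; \leq \; q(G, \Gamma) \; \leq \; 18\Delta.
    \end{equation}
    Moreover, if $G$ has a $1$-dependent hard-core process in which each
    vertex has value $1$ with probability $1/q$, for an integer $q$, then it
    has an automorphism-invariant $1$-dependent proper $18q$-coloring.
\end{Theorem}
\begin{proof}
    The upper bound is Theorem~\ref{thm:coloring}. In a $\Gamma$-invariant
    $1$-dependent proper $q$-coloring, all vertices have the same law, so some
    color has a constant probability $p \geq 1/q$. Its indicator is a
    $1$-dependent hard-core process, and Proposition~\ref{prop:lower_bound}
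    gives $q \geq \Delta + 1$. Under the hypothesis of the last assertion,
    the same proposition gives $q \geq \Delta + 1$, and
    Theorem~\ref{thm:coloring} applies with $18q$ colors.
\end{proof}

On lattices and trees, the lower bounds of~\cite{HL16} are sharper. They state
that a $1$-dependent proper coloring with identically distributed colors needs
at least $(d + 1)^{d + 1} / d^d$ colors on $\Z^d$, and at least
$\Delta^\Delta / (\Delta - 1)^{\Delta - 1}$ colors on the $\Delta$-regular
tree $T_\Delta$. Hence, for any vertex-transitive group $\Gamma$ of
automorphisms and any $d \geq 1$ and $\Delta \geq 2$,
\begin{equation}
    ed < q(\Z^d, \Gamma) \leq 36d
    \qquad \mbox{and} \qquad
    e(\Delta - 1) < q(T_\Delta, \Gamma) \leq 18\Delta.
\end{equation}
For the group of translations, the bound $36d$ improves on $4^d$ for all
$d \geq 4$.

\subsection{Other constraints}
Condition~\eqref{equ:sparse} does not require the constraints to be the same
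on all edges, nor the letters to be uniformly distributed.

\begin{Proposition} \label{prop:variants}
    Let $G$ be a graph of degree at most $\Delta$.
    \begin{enumerate}
        \item[(i)] Assume that each vertex $v$ is given a finitely supported
        distribution $\pi_v$ on a common set of colors, with all masses at
        most $1 / (18\Delta)$. Then $G$ has a $1$-dependent proper coloring
        in which $v$ has law $\pi_v$. In particular, $G$ has a
        $1$-dependent proper coloring from any lists of $18\Delta$ colors.
        \item[(ii)] If $\Delta \geq 2$, then $G$ has an
        automorphism-invariant random proper edge coloring with
        $36(\Delta - 1)$ colors in which any two vertex-disjoint sets of edges
        are colored independently.
        \item[(iii)] If $H$ is a finite graph on $m \geq 1$ vertices with
        minimum degree at least $(1 - 1 / (18\Delta)) \, m$, then there is an
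        automorphism-invariant $1$-dependent random homomorphism from $G$
        to~$H$.
    \end{enumerate}
\end{Proposition}
\begin{proof}
    For~(i), apply Theorem~\ref{thm:process} with $A_v$ the support of
    $\pi_v$, the forbidden pairs being the pairs of equal colors. For~(ii),
    apply Theorem~\ref{thm:coloring} to the line graph of $G$, which has
    degree at most $2(\Delta - 1)$. For~(iii), let each $\pi_v$ be uniform on
    the vertices of $H$ and forbid the pairs that are not edges of $H$. Each
    letter is then forbidden with at most $\beta m$ letters, and
    Theorem~\ref{thm:process} applies.
\end{proof}

The constant $18$ comes from Lemma~\ref{lem:series}, and we have no reason to
think that it is optimal. Our argument gives nothing new for stationary
colorings of $\Z^2$, where the minimum lies between $9$ and $16$
by~\cite{HL16}. It would be interesting to know whether $(e + o(1)) \Delta$
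colors suffice on $T_\Delta$, which would match the lower bound
asymptotically.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
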